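# The Classical Limit of Haag–Ruelle Scattering in Two Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the correspondence principle for the S-matrix of an interacting relativistic quantum field without cutoffs. In the $(\phi^n)_2$ theory with $n\ge6$ even, the Haag–Ruelle S-matrix maps a coherent state of order $1/\hbar$ incoming particles to a squeezed coherent state, with an error that vanishes in norm as $\hbar\to0$. The new centre is given by the scattering operator of the nonlinear Klein–Gordon equation, the phase by the classical action, and the squeezing by the linearized equation. The incoming wave is an arbitrary Schwartz function. As a consequence, Wigner measures of mixtures of such states are transported by classical scattering.

*Mathematics Subject Classification:* 81T08, 81Q20, 81U20.
*Keywords and phrases:* infinite dimensional semiclassical analysis, constructive quantum field theory, Haag–Ruelle theory, Wigner measures.

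## 1 Introduction

The correspondence principle predicts that the S-matrix of a bosonic field, acting on states with very many particles, reduces to the scattering operator of the classical field equation. Falconi [10, §2.2.6], having developed a semiclassical analysis that applies to non-Fock representations, poses the classical limit of Haag–Ruelle theory as an open problem. In this paper we solve it for coherent states in the $(\phi^n)_2$ theories with $n\ge6$.

The difficulty lies in the order of the limits. The S-matrix is defined by letting $t\to\pm\infty$ at fixed $\hbar$, whereas semiclassical approximations usually hold on bounded time intervals. Moreover, the Haag–Ruelle estimates are designed for a fixed number of particles with distinct velocities. A classical wave consists of about $1/\hbar$ particles sharing one wave function.

### 1.1 An overview of earlier results

Hepp [19] showed that at finite times a coherent state follows the classical flow, with fluctuations governed by the linearized equation. Ginibre and Velo [13] developed this method for nonrelativistic bosons, together with the scattering theory of the limiting equations. For $P(\phi)_2$, the finite-time limit was treated by Donald [7] and, with a space cutoff, in [3] and to all orders in [2].

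S-matrix elements with a *fixed* number of particles have an asymptotic perturbation series [9, 23]; see also [8]. This does not reach the regime in which the classical nonlinearity is of order one.

The closest result known to us is due to Ammari, Falconi and Olivieri [1]. They consider a Yukawa model in the Fock representation, with confined particles and an ultraviolet cutoff. They compute the limit of the amplitudes between two incoming or two outgoing states, but not between an incoming and an outgoing one. The formula proved below is the one suggested by formal stationary phase in the functional integral for the S-matrix [5].

### 1.2 The classical and quantum scattering operators

Throughout, $n\ge6$ is even, $\varepsilon=\sqrt\hbar$, $\lambda=\varepsilon^{n-2}\le\varepsilon^4$ and $\langle t\rangle=1+|t|$. The classical equation is
$$Lu+u^{n-1}=0,\qquad L=\Box+1,\quad \Box=\partial_t^2-\partial_x^2 .\tag{1.1}$$
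We write $\vec u=(u,\dot u)$ and $X=H^1\times L^2$. For $z$ in the Schwartz space $\mathcal S=\mathcal S(\mathbb R)$ and $\omega_\mu(p)=\sqrt{p^2+\mu^2}$, define the free waves
$$w^\mu_z(t,x)=\int\frac{dp}{\sqrt{4\pi\omega_\mu}}\,z(p)\,e^{ipx-i\omega_\mu t},\qquad u_z=2\,\mathrm{Re}\,w^1_z .$$
In Appendix A we deduce the following from the scattering theorems of [20, 22].

**Proposition 1.1.** *For every $z\in\mathcal S$, equation (1.1) has a unique finite-energy solution $u$ with $\|\vec u(t)-\vec u_z(t)\|_X\to0$ as $t\to-\infty$. It belongs to $C^2(\mathbb R;H^2)$. There is $\sigma(z)\in\mathcal S$ such that, with $z_-=z$ and $z_+=\sigma(z)$,*
$$\|\vec u(t)-\vec u_{z_\pm}(t)\|_X\le C\langle t\rangle^{-1}\quad(\pm t\ge0),\qquad \|u(t)\|_\infty\le C\langle t\rangle^{-1/2}.\tag{1.2}$$

Let $\phi$ be the infinite-volume quantum field with bare mass one and interaction $\frac\lambda n\int{:}\phi^n{:}$. Then $\varepsilon\phi$ is the quantization of (1.1) with Planck's constant $\hbar$. For small $\hbar$ this is a Wightman theory with Hilbert space $\mathcal H$, Hamiltonian $H$, vacuum $\Omega$ and an isolated one-particle shell [16]. Its time-zero Weyl operators $W(f,g)=e^{i(\phi(g)-\pi(f))}$ shift $(\phi,\pi)$ by $(f,g)$.

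Let $\mathcal F$ be the symmetric Fock space over $L^2(\mathbb R,dp)$, with vacuum $\Omega_0$, number operator $\mathcal N$ and Weyl operators $W_0(z)=e^{a^*(z)-a(z)}$. Haag–Ruelle theory provides isometries $V^\pm:\mathcal F\to\mathcal H$, which depend on $\hbar$. The S-matrix is $S_\hbar=(V^+)^*V^-$.

### 1.3 The classical limit of the S-matrix

Let $u$ be as in Proposition 1.1. Its action and the Hamiltonian of its fluctuations are
$$\Theta(z)=\Big(\frac12-\frac1n\Big)\iint u^n\,dt\,dx,\qquad Q(t)=\frac{n-1}2\int u^{n-2}(t,x)\,{:}\phi_0(t,x)^2{:}\,dx,$$
where $\phi_0$ is the free field of mass one on $\mathcal F$. The kernels of $Q(t)$ are Hilbert–Schmidt, and
$$\|Q(t)(\mathcal N+1)^{-1}\|\le C\|u^{n-2}(t)\|_2\le C\langle t\rangle^{-3/2}.$$
The Dyson series therefore defines a unitary propagator $B(t,s)$, $-\infty\le s,t\le\infty$, solving $i\partial_tB=Q(t)B$ and acting continuously on $D(\mathcal N)$ (cf. [13]). We set $B(z)=B(\infty,-\infty)$. This is the Bogoliubov scattering operator of the linearized equation.

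**Theorem 1.2.** *Let $z\in\mathcal S$, $\psi\in\mathcal F$ and $\Psi_\hbar=V^-W_0(z/\varepsilon)\psi$. Then*
$$\lim_{\hbar\to0}\Big\|\Psi_\hbar-e^{i\Theta(z)/\hbar}\,V^+W_0\big(\sigma(z)/\varepsilon\big)B(z)\psi\Big\|=0.\tag{1.3}$$
*In particular, in the strong operator topology,*
$$e^{-i\Theta(z)/\hbar}\,W_0\big(\sigma(z)/\sqrt\hbar\big)^*\,S_\hbar\,W_0\big(z/\sqrt\hbar\big)\longrightarrow B(z).$$
*Moreover, for every $t\in\mathbb R$ and $(f,g)\in X$,*
$$\lim_{\hbar\to0}\Big\|\Big(e^{itH}W(\varepsilon f,\varepsilon g)e^{-itH}-e^{i\int(g\,u(t)-f\,\dot u(t))}\Big)\Psi_\hbar\Big\|=0.\tag{1.4}$$

**Remark 1.3.** There is no smallness assumption on $z$, and asymptotic completeness is not assumed. The theorem covers every even power for which $\sigma$ exists: for $n=4$, even small solutions carry a logarithmic phase correction [6].

### 1.4 Three time scales

Set $T_1=\varepsilon^{-5/2}$ and $T_2=\varepsilon^{-11}$. For $|t|\le T_1$ we adapt Hepp's method to the interacting vacuum (§5). The main new step is the following estimate, which replaces infinite times by $\pm T_1$.

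**Theorem 1.4.** *Uniformly for $z$ in bounded subsets of $\mathcal S$,*
$$\big\|V^\pm W_0(z/\varepsilon)\Omega_0-e^{\pm iT_1H}W\big(\vec u_z(\pm T_1)/\varepsilon\big)\Omega\big\|\le C\varepsilon^{1/9}.$$

Between $T_1$ and $T_2$ the particle density is small. There we exponentiate a bounded Haag–Ruelle operator and expand in commutators. The leading term, a two-body interaction, is of order $\lambda^2$ thanks to Wick ordering (§3.3). Beyond $T_2$ we divide momentum space into cells so small that the particles typically occupy distant cells. They then separate quickly enough to overcome constants growing like $\hbar^{-C/\hbar}$.

## 2 Physical applications

### 2.1 An Egorov theorem for scattering

Following [10], a measure is the Wigner measure of a family of states, with no loss of mass, if the generating functionals of the states converge to its Fourier transform. Let $\mu$ be any Borel probability measure on $\mathcal S$ and $\mathsf d$ any density matrix on $\mathcal F$. Set
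$$\mathsf d_\hbar=\int W_0(z/\varepsilon)\,\mathsf d\,W_0(z/\varepsilon)^*\,d\mu(z).$$
This family has Wigner measure $\mu$.

**Corollary 2.1.** *The outgoing states $S_\hbar\mathsf d_\hbar S_\hbar^*$ have Wigner measure $\sigma_*\mu$:*
$$\lim_{\hbar\to0}\mathrm{Tr}\big(S_\hbar\mathsf d_\hbar S_\hbar^*\,W_0(\varepsilon y)\big)=\int e^{2i\,\mathrm{Im}\langle\sigma(z),y\rangle}d\mu(z)\qquad(y\in L^2).$$
*In the state $V^-\mathsf d_\hbar(V^-)^*$, the Wigner measure of the interacting field at time $t$ is the image of $\mu$ under $z\mapsto\vec u(t)$.*

*Proof.* We have $W_0(z/\varepsilon)^*W_0(\varepsilon y)W_0(z/\varepsilon)=e^{2i\,\mathrm{Im}\langle z,y\rangle}W_0(\varepsilon y)$, and $W_0(\varepsilon y)\to1$ strongly. Apply (1.3) and (1.4) to the eigenvectors of $\mathsf d$ and use dominated convergence. ∎

Taking $y=0$ shows that the probability of leaving the space of outgoing Haag–Ruelle states, for instance by forming bound states, tends to zero.

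### 2.2 Other perspectives

We do not treat $(\phi^4)_2$, where the classical problem is of long range, nor $(\phi^4)_3$, where the time-zero algebra is not locally Fock. It would also be interesting to extend Corollary 2.1 beyond mixtures of displaced states.

## 3 The $(\phi^n)_2$ theory at weak coupling

Constants in this section do not depend on $\lambda$. We write $\phi^k(t,f)$ for the $k$-th Wick power at time $t$ smeared in space, and $\phi^k(f)=\phi^k(0,f)$. For functions on spacetime, $\phi^k[g]=\int\phi^k(t,g(t))\,dt$. We also set $\Pi_E=\mathbf 1_{[0,E]}(H)$ and $\mathcal D=C^\infty(H)$.

### 3.1 Known facts

The following hold for small $\lambda$. For (F1)–(F3) see [14, 16, 17, 24, 25] and the books [15, 26].

**(F1)** Let $\nu_0$ be the Gaussian measure with covariance $(1-\Delta)^{-1}$ on $\mathbb R^2$, and $U_\Lambda=\frac1n\int_\Lambda{:}\phi^n{:}$. For rectangles with sides at least one and $c>0$, $\nu_0(e^{-cU_\Lambda})\le e^{C_c|\Lambda|}$. As $\Lambda$ grows, the normalized measures $e^{-\lambda U_\Lambda}\nu_0$ converge to an even, Euclidean invariant measure $\nu_\lambda$ satisfying the DLR equations. Its Osterwalder–Schrader reconstruction is $(\mathcal H,H,\Omega)$, and the vacuum is unique.

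**(F2)** The energy-momentum spectrum consists of the origin, a shell $E=\omega_m(p)$, and a subset of $\{E\ge\omega_{3/2}(p)\}$. The shell carries one irreducible representation of the Poincaré group, and $m\to1$ as $\lambda\to0$.

**(F3)** The time-zero Weyl operators form a locally Fock representation with cyclic vector $\Omega$, in which functions of the time-zero Euclidean field act by multiplication. The local algebras propagate with speed one. Let $H_\ell=H_0+\frac\lambda n\int_{-\ell}^\ell{:}\phi^n{:}$ be the cutoff Hamiltonian on Fock space, with ground state $\Omega_\ell$ and ground state energy $E_\ell$. On each local algebra, $H_\ell$ generates the dynamics for bounded times when $\ell$ is large, and the states $\Omega_\ell$ converge to $\Omega$. The Wick powers are scalar fields. On $\mathcal D$ one has $\dot\phi=\pi$ and $L\phi=-\lambda\phi^{n-1}$.

**(F4)** (Haag–Ruelle theory [4, 18].) A *creation operator* is $Y(t)=\int w^m_z(t,x)\,b(t,x)\,dx$, where $z\in C_c^\infty$ and $b$ is a bounded local operator smeared with a Schwartz function. The energy-momentum transfer of $b$ must be a compact subset of $\{E>0\}$ meeting the spectrum only in the shell. Then $\xi=Y(t)\Omega$ is a one-particle vector independent of $t$, and $Y(t)^*\Omega=0$. For disjoint momentum supports,
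$$Y_1(t)\cdots Y_N(t)\Omega\longrightarrow V^\pm a^*(\xi_1)\cdots a^*(\xi_N)\Omega_0\qquad(t\to\pm\infty).$$

**(F5)** (Cluster theorem [11].) If $A,A'$ are bounded and $[e^{itH}Ae^{-itH},A']=0$ for $|t|<\tau$, then their truncated vacuum correlation is at most $e^{-m\tau}\|A\|\|A'\|$.

### 3.2 Uniform local bounds

The next lemma follows by the method of multiple reflections (cf. [12, 17]). We include the proof because uniformity in $\lambda$ matters.

**Lemma 3.1.** *There are constants $C,p_0$ such that the following hold, also in the cutoff theories with large $\ell$.*

*(a) If $F\ge0$ depends on the field in $[-j,j]^2$ and $1\le j\le\lambda^{-1/2}$, then $\nu_\lambda(F)\le C\|F\|_{L^{p_0}(\nu_0)}$.*

*(b) If $O$ is a function of the time-zero field in an interval of length two and $E\ge1$, then $\|O\,\Pi_E\|\le C\|O\|_{L^{CE}(\nu_0)}$.*

*Proof.* Let $F\ge0$ be bounded and depend on the field in $[0,b]\times[-a,a]$, with $1\le a<\ell$. Define an operator on Fock space by
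$$\langle\psi,T_F\psi'\rangle=e^{bE_\ell}\int\overline{\psi(\phi|_{t=0})}\;F\,e^{-\lambda U_{[0,b]\times[-\ell,\ell]}}\,\psi'(\phi|_{t=b})\,d\nu_0 .$$
It preserves positivity, so $\|T_F\|=\lim_N\langle1,(T_FT_F^*)^N1\rangle^{1/2N}$. The scalar product equals
$$e^{2NbE_\ell}\,\nu_0\big(F_1\cdots F_{2N}\,e^{-\lambda U_{[0,2Nb]\times[-\ell,\ell]}}\big),$$
where the $F_i$ are successive reflections of $F$.

Let $Z_\ell$ be the partition function of this long rectangle. Condition the interaction in $\pm x>a$ on the line $x=\pm a$. This produces two functions, each of squared $L^2$ norm $Z_{\ell-a}$. The lines are at distance at least two. By hypercontractivity there is thus a fixed $q<\infty$ such that the expectation is at most
$$Z_{\ell-a}\,\|F_1\cdots F_{2N}\|_q\,\big\|e^{-\lambda U_{[0,2Nb]\times[-a,a]}}\big\|_q .$$

The function $\ell\mapsto Z_\ell$ is convex by Nelson's symmetry, at least one by Jensen's inequality, and equal to one at zero. Hence $Z_{\ell-a}\le Z_\ell$. Also $Z_\ell^{1/2N}\to e^{-bE_\ell}$. By (F1) and Jensen's inequality, the last factor is at most $e^{C\lambda Nab}$. Finally, separate even and odd $i$ by the Cauchy–Schwarz inequality, and apply hypercontractivity across the resulting gaps of width $b$. This bounds the middle factor by $\|F\|_p^{2N}$, with $p=C(1+1/b)$. Thus
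$$\|T_F\|\le e^{C\lambda ab}\,\|F\|_{L^{C(1+1/b)}(\nu_0)} .$$

Taking the expectation in $\Omega_\ell$ gives (a). Taking $b=1/E$ and $F=|O|^2$, placed at time $b/2$, gives (b). By (a), the local densities are bounded in the dual of $L^{p_0}(\nu_0)$. They converge weakly there, so both bounds pass to $\ell=\infty$. ∎

In particular, for $k\le n-1$ and $f$ supported in an interval of length two,
$$\|\phi^k(f)\Pi_E\|\le CE^{k/2}\|f\|_\infty,\qquad\|\phi^k(f)^2(1+H)^{-n}\|\le C\|f\|_\infty^2.\tag{3.1}$$

### 3.3 Wick powers at low energy

In the free theory, $\phi^k$ creates $k$ particles from the vacuum. The following is a quantitative version for the interacting theory.

**Lemma 3.2.** *Fix a nonnegative bump function $f$ supported in $[-\frac12,\frac12]$. For $1\le k\le n-1$, $\|\Pi_{k-1/2}\,\phi^k(f)\Omega\|\le C\lambda$.*

*Proof.* Let $\Lambda_j=(-j,j)^2$. Let $\mathbb E_0^j$ and $\mathbb E^j_\lambda$ be the conditional expectations for $\nu_0$ and $\nu_\lambda$, given the field outside $\Lambda_j$. Set $F_0=\phi^k(f)$ and $F_j=\mathbb E_0^jF_0$.

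By the Markov property, $F_j$ depends only on the field on $\partial\Lambda_j$. It lies in the $k$-th Wiener chaos. In $H^{-1}(\mathbb R^2)$, the projection onto distributions supported outside $\Lambda_j$ has norm at most $Cj^Ce^{-j}$ on those supported in $\bar\Lambda_1$, by the decay of the covariance. Hence $\|F_j\|_{L^p(\nu_0)}\le C_pj^Ce^{-kj}$.

Let $D_j=F_{j-1}-F_j$ and $Z_j=\mathbb E_0^je^{-\lambda U_{\Lambda_j}}$. The DLR equation reads $Z_j\mathbb E^j_\lambda D_j=\mathbb E^j_0(D_je^{-\lambda U_{\Lambda_j}})$. Since $\mathbb E_0^jD_j=0$,
$$\mathbb E^j_\lambda D_j=(1-Z_j)\,\mathbb E^j_\lambda D_j+\mathbb E_0^j\big(D_j(e^{-\lambda U_{\Lambda_j}}-1)\big).$$
For $j\le J=\lfloor\lambda^{-1/2}\rfloor$, (F1) gives $\|e^{-\lambda U_{\Lambda_j}}-1\|_{L^p(\nu_0)}\le C_p\lambda j$. Hölder's inequality and Lemma 3.1(a) then give
$$\|\mathbb E^j_\lambda D_j\|_{L^2(\nu_\lambda)}\le C\lambda j^Ce^{-kj}.$$

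Let $E=k-\frac12$. For $F$ depending on the field in $\bar\Lambda_j$, let $[F]_j\in\mathcal H$ be the Osterwalder–Schrader vector of its time translate by $j$. The vector $\mathcal L(F)=e^{jH}\Pi_E[F]_j$ does not depend on $j$, and $\|\mathcal L(F)\|\le e^{jE}\|F\|_{L^2(\nu_\lambda)}$. The half-plane $t\le-j$ lies outside $\Lambda_j$, so $\mathcal L(F)=\mathcal L(\mathbb E^j_\lambda F)$. Therefore
$$\Pi_E\phi^k(f)\Omega=\mathcal L(F_J)+\sum_{j=1}^J\mathcal L(\mathbb E_\lambda^jD_j).$$
Its norm is at most $CJ^Ce^{-J/2}+C\lambda\sum_jj^Ce^{-j/2}\le C\lambda$. ∎

Let $\langle\phi^k\rangle$ be the vacuum expectation of $\phi^k$, and $\rho_k$ its Källén–Lehmann measure:
$$\|\phi^k[g]\Omega\|^2=\Big|\langle\phi^k\rangle\int g\Big|^2+\int\rho_k(dM)\int\frac{dp}{4\pi\omega_M}\,|\tilde g(\omega_M,p)|^2,\qquad\tilde g(E,p)=\int g\,e^{iEt-ipx}.$$
Applied to $\phi^k(f)$, with $f$ as in Lemma 3.2, the bound (3.1) gives $\int\rho_k(dM)/M\le C$. Hence, for arbitrary $f$,
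$$\|\phi^k(f)\Omega\|\le C\|f\|_2+|\langle\phi^k\rangle|\,\|f\|_1 .\tag{3.2}$$
The odd expectations vanish, and Lemma 3.2 gives
$$|\langle\phi^k\rangle|\le C\lambda\quad(k\ge1),\qquad\rho_k([0,3])\le C\lambda^2\quad(k\ge4).\tag{3.3}$$

The commutation relations give $\rho_1(\mathbb R)=1$. The field equation gives $(M^2-1)^2\rho_1=\lambda^2\rho_{n-1}$. With $\mathsf Z=\rho_1(\{m\})$ we obtain $\int M\,d\rho_1\le C$ and, using (3.3) for the mass,
$$|1-\mathsf Z|+|1-m^2|\le C\lambda^2.\tag{3.4}$$
We identify the one-particle space with $L^2(dp)$ so that the one-particle part of $\phi[g]\Omega$ is $\sqrt{\mathsf Z}\,\tilde g(\omega_m,p)/\sqrt{4\pi\omega_m}$.

It also follows that $\|\pi(f)\Omega\|\le C\|f\|_{H^1}$. By the Weyl relations, $W$ extends strongly continuously to $X$, and
$$\|(W(\gamma)-W(\gamma'))\Omega\|\le C(1+\|\gamma\|_X)\|\gamma-\gamma'\|_X.\tag{3.5}$$
The same bound holds for $W_0$, with the $L^2$ norm.

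### 3.4 Weyl operators along a path

**Lemma 3.3.** *For real $v\in C^2(\mathbb R;H^2)$,*
$$\frac d{dt}\,e^{itH}W(\vec v(t))\Omega=i\,e^{itH}W(\vec v(t))\,\mathcal K_v(t)\,\Omega,$$
*where*
$$\mathcal K_v=\phi(Lv)+\frac12\int vLv+\frac\lambda n\sum_{k=0}^{n-1}\binom nk\phi^k(v^{n-k}).$$

*Proof.* Suppose first that $v\in C_c^\infty(\mathbb R^2)$, and work with $H_\ell-E_\ell$ for large $\ell$. The vector $\Omega_\ell$ belongs to $D(H_0)\cap\bigcap_{p<\infty}L^p$. This space is contained in $D(H_\ell)$ and is preserved by the Weyl operators. The identity then follows by shifting $(\phi,\pi)$ in $H_\ell$ and using
$$W^*\dot W=i\big(\phi(\ddot v)-\pi(\dot v)\big)+\frac i2\int(v\ddot v-\dot v^2).$$

Integrate in time, pair with $A\Omega_\ell$ for a bounded local $A$, and let $\ell\to\infty$ using (F3). The unbounded factor $\mathcal K_v$ can be truncated, because its moments in $\Omega_\ell$ are uniformly bounded by Lemma 3.1. General $v$ follow by approximation, using (3.2) and (3.5). ∎

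## 4 Coherent Haag–Ruelle states

In this section we prove Theorem 1.4 for the sign $+$. The other case is symmetric.

Fix a small $\eta>0$ and let $R=\varepsilon^{-\eta}$. A quantity is *negligible* if it is $O(\varepsilon^k)$ for every $k$. We write $A\prec A'$ if $A\le CR^{C'}A'$ up to a negligible term, with $C'$ independent of $\eta$. Finitely many exponents $C'$ occur, and $\eta$ is chosen small compared with their inverses.

### 4.1 Bounded creation operators

Fix an even function $\zeta\ge0$, supported in $[-1,1]$ and equal to one near zero, with $\sum_j\zeta(\cdot-j)=1$ and $|\zeta^{(k)}|\le C^{k+1}k!^{10/9}$. Multiply first the Fourier transform of $z$, and then the resulting function of $p$, by $\zeta(\cdot/R)$. This changes $z$ negligibly in $\mathcal S$. By (3.5) we may therefore assume
$$\operatorname{supp}z\subset[-R,R],\qquad|z^{(k)}|\le C(CR)^kk!^{10/9}.\tag{4.1}$$

Let $w=w^m_z$ and $v=2\,\mathrm{Re}\,w$. Let $h=Rh_1(R\,\cdot)$, where $h_1\ge0$ is an even bump function of integral one supported in $[-\frac1{10},\frac1{10}]$. Then $|\hat h-1|\le\frac12$ on the complex disc $|p|\le2R$. So there is a wave $w^\flat$ with $h*w^\flat=w$ whose amplitude also satisfies (4.1). Put $v^\flat=2\,\mathrm{Re}\,w^\flat$. By stationary phase, these waves and their derivatives are $O(\langle t\rangle^{-1/2})$ and decrease rapidly in $|x|\ge2|t|$.

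Define the bounded, odd, local observable
$$\mathsf b=\max\big(-R,\min(\phi(h),R)\big),\qquad\mathsf b[g]=\int g(t,x)\,\mathsf b(t,x)\,dt\,dx .$$
Under $\nu_0$, the Gaussian variable $\phi(h)$ has variance $O(\log R)$. By Lemma 3.1(b), for every fixed $K$,
$$\|(\phi(h)-\mathsf b)\,\Pi_{KR}\|\ \text{ is negligible.}\tag{4.2}$$

Let $\chi(t)$ have Fourier transform $\zeta(10RE)$, and set $\chi_T=\chi(\cdot-T)$. Then $\int\chi=1$, and $\chi$ and its derivatives are $O(e^{-c|t/R|^{9/10}})$. Define
$$Y(T)=\frac i\varepsilon\,\mathsf b\big[2\chi_T\dot w^\flat+\dot\chi_Tw^\flat\big],\qquad G(T)=Y(T)-Y(T)^* .$$
The energy-momentum transfer of $Y(T)$ lies in $\{p\in\operatorname{supp}z,\ |E-\omega_m(p)|\le1/(10R)\}$. By (F2), $Y$ is a creation operator. Computing the Fourier transform of the test function on the shell and using (4.2), we find that
$$\xi:=Y(T)\Omega=\sqrt{\mathsf Z}\,z/\varepsilon\quad\text{up to a negligible error in }L^2.\tag{4.3}$$

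We shall prove the three estimates
$$\big\|e^{iT_1H}W(\vec v(T_1)/\varepsilon)\Omega-e^{G(T_1)}\Omega\big\|\prec\varepsilon,\tag{4.4}$$
$$\big\|e^{G(T_1)}\Omega-e^{G(T_2)}\Omega\big\|\prec\varepsilon^{1/2},\tag{4.5}$$
$$\big\|e^{G(T_2)}\Omega-V^+W_0(\xi)\Omega_0\big\|\prec\varepsilon^{1/8}.\tag{4.6}$$
By (3.4), $\|\vec v(T_1)-\vec u_z(T_1)\|_X\le C\lambda^2T_1$ and $\|\xi-z/\varepsilon\|\le C\lambda^2/\varepsilon$. In view of (3.5), the three estimates imply Theorem 1.4.

### 4.2 Comparison with Weyl operators

Let $T\in[T_1,T_2]$. The small parameter is the local amplitude
$$\alpha=\varepsilon^{-1}T^{-1/2}\le T^{-1/10}\le\varepsilon^{1/4}.$$
With $\vartheta_l(x)=\zeta(x/R^3-l)$, we have $G=\sum_lG_l$ and $\partial_TG=\sum_lJ_l$, where
$$G_l=\frac i\varepsilon\mathsf b\big[\vartheta_l(2\chi_T\dot v^\flat+\dot\chi_Tv^\flat)\big],\qquad J_l=-\frac i\varepsilon\mathsf b\big[(\Box+m^2)(\vartheta_l\chi_Tv^\flat)\big].$$
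These operators are odd and anti-self-adjoint. They have norm $\prec\alpha$ and change the energy by at most $2R$. The terms with $|l|>T$ have a negligible sum. Up to negligible errors, $G_l$ and $J_l$ are localized in the box
$$\mathcal O_l=\{|t-T|\le R^2,\ |x-lR^3|\le R^3+1\}.$$
Boxes with $|l-l'|\ge3$ are spacelike separated.

Fix a large integer $K$, depending only on $n$, and put $G_{[l]}=\sum_{|l'-l|\le3K}G_{l'}$. If $O$ is bounded and localized in $\mathcal O_l$, and $k\le K$, then
$$\mathrm{ad}_G^kO=\mathrm{ad}^k_{G_{[l]}}O+\text{negligible}\cdot\|O\|,\qquad\|G_{[l]}\|\prec\alpha.\tag{4.7}$$
This is an elementary bound of Lieb–Robinson type [21].

**Lemma 4.1.** *Let $O$ be a time and space translate either of $\phi(h)-\mathsf b$, or of an operator $\phi^k(f)$ as in (3.1) with $f$ real and $\|f\|_\infty\le1$. For $0\le s\le1$ we have $\|Oe^{sG}\Omega\|\le\varepsilon^{-C}$. If $O$ is localized in some $\mathcal O_l$, then*
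$$\|Oe^{sG}\Omega\|\le C\|O\,\Pi_{2KR}\|+\varepsilon^{10}.$$

*Proof.* Taylor's formula gives $\|(1-\Pi_{2RN})e^{sG}\Omega\|\le\|G\|^{N+1}/(N+1)!$. Since $\|G\|\le\varepsilon^{-C}$, we have $e^{sG}\Omega\in\mathcal D$ and $\|(1+H)^ne^{sG}\Omega\|\le\varepsilon^{-C}$. By Lemma 3.1(b), $\|O^2e^{sG}\Omega\|\le\varepsilon^{-C}$. This proves the first claim.

It also lets us replace $O$ by $O'=O\mathbf 1_{|O|\le\varepsilon^{-C-11}}$, with an error at most $\varepsilon^{11}$. Expand $e^{-sG}O'e^{sG}$ to order $K$ and use (4.7). The remainder is $\prec\alpha^K\|O'\|$, hence at most $\varepsilon^{11}$ for $K$ large. In each of the other terms, applied to $\Omega$, the operator $O'$ acts on a vector of energy at most $2KR$, and $\|G_{[l]}\|\le\frac12$. ∎

*Proof of (4.4).* Set
$$A(t)=\phi(t,\dot v(t))-\pi(t,v(t)),\qquad \mathfrak j=-(\Box+m^2)\phi=(1-m^2)\phi+\lambda\phi^{n-1}.$$
Then $e^{iA(t)/\varepsilon}\Omega=e^{itH}W(\vec v(t)/\varepsilon)\Omega$, and $\dot A(t)=\mathfrak j(t,v(t))$ on $\mathcal D$. Integration by parts in time gives
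$$\Phi:=\int\chi_T(t)A(t)\,dt=\phi\big[2\chi_T\dot v+\dot\chi_Tv\big].$$
So $i\Phi/\varepsilon$ is $G$ with $\mathsf b$ replaced by $\phi(h)$. Moreover
$$\Phi-A(t)=\int dt'\,\chi_T(t')\int_t^{t'}\mathfrak j(t'',v(t''))\,dt''.\tag{4.8}$$

Take $t=T=T_1$ and split $v$ into pieces supported in intervals of length two. For $|t''-T|\le R^2$, their suprema sum to $O(T^{1/2})$. Times further from $T$ contribute negligibly. Lemma 4.1, (3.1) and (4.2) give
$$\big\|(iA(T)/\varepsilon-G)\,e^{sG}\Omega\big\|\prec\varepsilon^{-1}T_1^{1/2}(\lambda+\varepsilon^{10})\le\varepsilon .$$
Duhamel's formula now yields (4.4). ∎

### 4.3 Intermediate times

Let $C_l^k=\mathrm{ad}^k_{G_{[l]}}J_l$ for $k\le K$.

**Lemma 4.2.** *We have $\|C_l^k\Omega\|\prec\lambda\alpha^{k+1}$. Moreover*
$$\|C^1_l\Omega\|\prec\lambda^2\alpha^2,\qquad|\langle\Omega,C^3_l\Omega\rangle|\prec\lambda^2\alpha^4 .$$

*Proof.* Write $O_*(\beta)$ for a quadratic form whose restriction to vectors of energy at most $K'R$ has norm $\prec\beta$, for each fixed $K'$. Let $g_l=\chi_T\,h*(\vartheta_lv^\flat)$. By (4.2), the field equation and (3.4),
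$$J_l=\frac{i\lambda}\varepsilon\,\phi^{n-1}[g_l]+O_*(\lambda^2\alpha).$$
By (3.1), $J_l=O_*(\lambda\alpha)$. All factors in $C_l^k$ change the energy by $O(R)$, so the first bound follows.

Next, let $\phi^k(t,f)$ be localized in $\mathcal O_l$, with $1\le k\le n-1$. We claim that
$$[\phi^k(t,f),G_{[l]}]=\frac k\varepsilon\,\phi^{k-1}(t,fv(t))+O_*(\lambda\alpha\|f\|_\infty).$$
Indeed, by locality and (4.2) we may replace $G_{[l]}$ by $i\Phi/\varepsilon$. The commutator with $iA(t)/\varepsilon$ is exactly the first term. In (4.8), only the part of $v$ within distance $3R^2$ of $\operatorname{supp}f$ contributes non-negligibly to the commutator. By (3.1), this part of $\varepsilon^{-1}(\Phi-A(t))$ is $O_*(\lambda\alpha)$.

Iterating the claim, we get numerical constants $c_k$ such that
$$C_l^k=c_k\,\lambda\,\varepsilon^{-k-1}\phi^{n-1-k}[g_lv^k]+O_*(\lambda^2\alpha^{k+1})\qquad(k\le3).$$
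For $k=3$ we have $n-4\ge2$ and $\|g_lv^3\|_1\prec T^{-2}$. The last bound of the lemma then follows from (3.3).

For $k=1$, we first show that $\widetilde{g_lv}(E,p)$ is negligible where $E^2-p^2\ge9$. Split $z$ into the pieces $\zeta(R^3p-a)z$, $a\in\mathbb Z$, and expand the product $g_lv$.

- Two pieces with $|a-a'|\ge3$ have velocities separated by $cR^{-6}$. Since $T\ge T_1$, their product is negligible by non-stationary phase.
- For $|a-a'|\le2$, the Fourier transform is negligible except at points
$$\pm(\omega_m(q),q)\pm(\omega_m(q'),q')+(E_1,p_1),$$
with $|q|\le R$, $|q-q'|\le4R^{-3}$, $|E_1|\le1/(10R)$ and $|p_1|\le R^{-2}$. At such points $E^2-p^2\le4m^2+1<9$.

Now $\|g_lv\|_1\prec T^{-1}$ and $n-2\ge4$. The Källén–Lehmann representation and (3.3) give
$$\|\Pi_{4R}\,\phi^{n-2}[g_lv]\Omega\|\prec\lambda T^{-1}.$$
The vector $C^1_l\Omega$ has energy at most $4R$, so $\|C^1_l\Omega\|\prec\lambda^2\alpha^2$. ∎

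*Proof of (4.5).* Write $\dot G=\partial_TG$. From $\partial_Te^G=e^G\int_0^1e^{-sG}\dot Ge^{sG}ds$ and Taylor's formula,
$$\|\partial_Te^G\Omega\|\le\sum_{k<K}\|(\mathrm{ad}_G^k\dot G)\Omega\|+\|\mathrm{ad}_G^K\dot G\|.$$
By (4.7), $\mathrm{ad}^k_G\dot G=\sum_{|l|\le T}C_l^k$ up to a negligible error. For $K\ge29$, the last term is therefore $\prec T\alpha^{K+1}\le T^{-2}$.

Up to negligible errors, $C_l^k$ is localized within distance $CR^3$ of $\mathcal O_l$. By (F5), only $O(T)$ pairs $(l,l')$ have a non-negligible truncated correlation. Hence the component of $(\mathrm{ad}_G^k\dot G)\Omega$ orthogonal to $\Omega$ has norm $\prec T^{1/2}\max_l\|C_l^k\Omega\|$.

Since $G\Omega=\xi$ does not depend on $T$, we have $\dot G\Omega=0$. So the term $k=0$ vanishes, and so does the vacuum component for $k=1$. For even $k$ the vacuum component vanishes by parity. For the remaining $k$ it is $\prec T\max_l|\langle\Omega,C^k_l\Omega\rangle|$. Lemma 4.2 now gives
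$$\begin{aligned}\|\partial_Te^G\Omega\|&\prec T^{1/2}\lambda^2\alpha^2+T^{1/2}\lambda\alpha^3+T\lambda^2\alpha^4+T\lambda\alpha^6+T^{-2}\\&\prec\varepsilon^6T^{-1/2}+\varepsilon T^{-1}+\varepsilon^{-2}T^{-2}.\end{aligned}$$
The integral over $[T_1,T_2]$ is $\prec\varepsilon^{1/2}$. ∎

### 4.4 The dilute regime

Let $\kappa=\varepsilon^{17/4}$ and $\zeta_j(p)=\zeta(p/\kappa-j)$. Define $w_j^\flat$ and $Y_j(t)$ as before, with $\zeta_jz$ in place of $z$. Then $Y=\sum_jY_j$ and $Y_j\Omega=\xi_j:=\zeta_j\xi$. There are at most $CR/\kappa$ labels $j$.

Put $\varrho=\kappa\varepsilon^{-2}$. By (4.3), $\int_I|\xi|^2\le C\varrho$ on every interval $I$ of length $O(\kappa)$. Also
$$\|\xi\|^2\varrho\le C\varepsilon^{1/4},\qquad (R/\kappa)\,\varrho^2\prec\varepsilon^{1/4}.\tag{4.9}$$

**Lemma 4.3.** *Let $t\ge T_2$, and let $Y_j^\sharp$ denote $Y_j(t)$, $Y_j(t)^*$ or $\dot Y_j(t)$. Then $\|Y_j^\sharp\|\le t^C$ and $\|[Y_j^*,Y_i]\|\prec\varrho$. If $|i-j|\ge3$, then*
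$$\|[Y_j^\sharp,Y_i]\|\le\exp\big(-\varepsilon^{-2.2}(t/T_2)^{0.9}\big).\tag{4.10}$$
*If $|i-j|\le2$, then $Y_j^*Y_i\Omega=\langle\xi_j,\xi_i\rangle\Omega$.*

*Proof.* The first bound is immediate from the definition. The operators $\mathsf b(t',x')$ and $\mathsf b(t'',x'')$ commute unless $|x'-x''|\le|t'-t''|+2$. Since $\|w_j^\flat\|_2+\|\dot w_j^\flat\|_2\le CR\kappa^{1/2}$, Young's inequality gives the second bound. For $|i-j|\le2$, the vector $Y_j^*Y_i\Omega$ has energy below $m$, which proves the last assertion.

To prove (4.10), let $I_j=\omega_m'([(j-1)\kappa,(j+1)\kappa])$. For $|i-j|\ge3$, these velocity intervals are separated by $c\kappa R^{-3}$. Suppose that $d=\operatorname{dist}(x/t',I_j)\ge\kappa R^{-4}$, and substitute $p=\kappa(j+q)$ in the integral defining $w_j^\flat(t',x)$.

By (4.1), the $k$-th derivative of the amplitude in $q$ is at most $C^{k+1}k!^{10/9}$. The derivative of the phase is analytic, with modulus at least $\kappa t'd/2$, in a complex $cR^{-4}$-neighbourhood of $[-1,1]$. Thus $k$ integrations by parts give the bound $C\big(CR^4/(\kappa t'd)\big)^kk!^{10/9}$. Optimizing in $k$,
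$$|w_j^\flat(t',x)|\le C\exp\big(-c(\kappa t'dR^{-4})^{0.9}\big).$$
The same holds for time derivatives, with an extra power of $R$.

We may therefore restrict the test function of $Y^\sharp_j$ to the region where $|t'-t|\le t\kappa R^{-4}$ and $\operatorname{dist}(x/t',I_j)\le\kappa R^{-4}$. The error is at most $t^C\exp(-c(t\kappa^2R^{-8})^{0.9})$. The restricted operators for $i$ and $j$ commute by locality. Since $T_2\kappa^2=\varepsilon^{-5/2}$, (4.10) follows. ∎

*Proof of (4.6).* Let $N_0=\lceil\varepsilon^{-2.1}\rceil$. Call a set $S$ of labels *admissible* if its elements are at mutual distance at least $5$. Put $\psi_S=\prod_{j\in S}a^*(\xi_j)\Omega_0$.

*Step 1: admissible states.* Let $S$ be admissible with $|S|\le N_0+1$. Differentiate $\prod_{j\in S}Y_j(t)\Omega$ and commute $\dot Y_j$ to the right, where it annihilates $\Omega$. By Lemma 4.3, the derivative has norm at most $t^{CN_0}\exp(-\varepsilon^{-2.2}(t/T_2)^{0.9})$. Integrate from $T_2$ to infinity and use (F4). With $Y_j=Y_j(T_2)$ from now on,
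$$V^+\psi_S\approx\prod_{j\in S}Y_j\,\Omega,$$
where $\approx$ denotes an error at most $\exp(-\varepsilon^{-2.15})$. Each label is within distance two of at most one element of $S$. For $|S|\le N_0$, Lemma 4.3 thus also gives
$$Y_jV^+\psi_S\approx V^+\psi_{S\cup\{j\}}\quad(\operatorname{dist}(j,S)\ge5),\qquad Y_j^*V^+\psi_S\approx V^+a(\xi_j)\psi_S\quad(\text{all }j).\tag{4.11}$$
The number of such sets is at most $\exp(CN_0\log\varepsilon^{-1})$. So these errors remain negligible after summation over $S$ and $j$.

*Step 2: a coherent state with exclusion.* For $0\le s\le1$ define
$$\psi(s)=e^{-s^2\|\xi\|^2/2}\sum_{S\text{ admissible},\ |S|\le N_0}s^{|S|}\psi_S .$$
Let $c(p_1,\dots,p_N)$ be the wave function of $W_0(s\xi)\Omega_0$. Then $|c|^2$ is the law $\mathbb P$ of a Poisson process with intensity $s^2|\xi|^2dp$.

Give each $p_i$ independently the label $j$ with probability $\zeta_j(p_i)$. Let $\mathsf p(p_1,\dots,p_N)$ be the probability that the labels are distinct and admissible, and set $\mathsf p=0$ for $N>N_0$. Then $\psi(s)=c\,\mathsf p$.

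We have $\mathsf p=1$ unless $N>N_0$ or two points are within $6\kappa$ of each other. Since $\|\xi\|^2\le C\varepsilon^{-2}$, the probability $\mathbb P(N\ge N_0)$ is negligible. By (4.9),
$$\|\psi(1)-W_0(\xi)\Omega_0\|^2\le C\varepsilon^{1/4}.\tag{4.12}$$

*Step 3: the evolution in $s$.* Let $\psi^{[j]}$ be the part of the sum defining $\psi(s)$ in which $\operatorname{dist}(j,S)\le4$. Apply (4.11). The terms of $YV^+\psi$ with $\operatorname{dist}(j,S)\ge5$ reproduce the derivative of the factors $s^{|S|}$. The only exception is a term with $N_0+1$ particles. Its norm is at most $(N_0+1)\|\xi\|^{N_0+1}/\sqrt{(N_0+1)!}$, which is negligible. Thus, up to a negligible vector,
$$\big(\partial_s-G(T_2)\big)V^+\psi=V^+\big(a(\xi)-s\|\xi\|^2\big)\psi-\sum_jY_jV^+\psi^{[j]} .\tag{4.13}$$

The wave function of $a(\xi)\psi$ is $s\,c\int|\xi(q)|^2\,\mathsf p(q,\cdot)\,dq$. For $N<N_0$, we have $\mathsf p(q,\cdot)=\mathsf p$ unless $q$ is within $6\kappa$ of some $p_i$. The first term in (4.13) therefore has norm $\prec\varrho\,(\mathbb EN^2)^{1/2}\prec\varepsilon^{1/4}$.

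For the second term, let $\mathcal A_j$ be the event that some point lies within $5\kappa$ of $j\kappa$. Then $\mathbb P(\mathcal A_j)\le C\varrho$ and $|\psi^{[j]}|\le|c|\mathbf 1_{\mathcal A_j}$. Moreover $|a(\xi_i)\psi^{[j]}|\le C\varrho|c|$ pointwise, with an additional factor $\mathbf 1_{\mathcal A_j}$ if $|i-j|>10$. By (4.11), up to a negligible error,
$$\langle Y_iV^+\psi^{[i]},Y_jV^+\psi^{[j]}\rangle=\langle a(\xi_j)\psi^{[i]},a(\xi_i)\psi^{[j]}\rangle+\langle V^+\psi^{[i]},[Y_i^*,Y_j]V^+\psi^{[j]}\rangle .$$
For $|i-j|\le10$ this is $\prec\varrho^2$, by Lemma 4.3. For $|i-j|>10$ the commutator is negligible and $\mathcal A_i,\mathcal A_j$ are independent, so it is $\prec\varrho^4$. Summing over $i,j$ and using (4.9),
$$\Big\|\sum_jY_jV^+\psi^{[j]}\Big\|^2\prec\varepsilon^{1/4}.$$

Since $V^+\psi(0)=\Omega$ and $e^{sG}$ is unitary, (4.13) gives $\|V^+\psi(1)-e^{G(T_2)}\Omega\|\prec\varepsilon^{1/8}$. Together with (4.12), this proves (4.6) and completes the proof of Theorem 1.4. ∎

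## 5 Proof of Theorem 1.2

Let $\theta(t)=(\frac12-\frac1n)\int_{-\infty}^t\int u^n$, so that $\theta(-\infty)=0$ and $\theta(\infty)=\Theta(z)$. Let $\mathcal C\subset\mathcal F$ be the span of the linearly independent vectors $W_0(y)\Omega_0$, $y\in\mathcal S$. It is dense and invariant under $e^{it\mathcal N}$, hence a core for $\mathcal N$. Define linear maps $\mathcal J_t:\mathcal C\to\mathcal H$ by
$$\mathcal J_tW_0(y)\Omega_0=e^{i\theta(t)/\hbar}e^{itH}W(\vec u(t)/\varepsilon)\,W(\vec u_y(t))\,\Omega .$$
Define also the isometries $\mathcal J_{\pm\infty}=e^{i\theta(\pm\infty)/\hbar}V^\pm W_0(z_\pm/\varepsilon)$.

*Step 1: the derivative.* Apply Lemma 3.3 to $v=u/\varepsilon+u_y$. By (1.1), the terms of order $\varepsilon^{-1}$ containing $\phi$ cancel. The scalar term of order $\varepsilon^{-2}$ is $-\dot\theta/\hbar$. The scalar term $\frac1{2\varepsilon}\int u^{n-1}u_y$ cancels against the derivative of the phase in the Weyl relation. What remains is
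$$\frac d{dt}\mathcal J_tW_0(y)\Omega_0=i\,e^{i\theta/\hbar}e^{itH}W(\vec u/\varepsilon)W(\vec u_y)\,(q_y+r_y)\,\Omega,\tag{5.1}$$
where
$$q_y=\frac{n-1}2\int u^{n-2}{:}(\phi+u_y)^2{:}\,,$$
$$r_y=\frac1n\sum_{k=3}^{n-1}\binom nk\varepsilon^{k-2}\int u^{n-k}{:}(\phi+u_y)^k{:}\;+\;\frac\lambda n\int\big({:}(\phi+u_y)^n{:}-{:}\phi^n{:}\big).$$

Each term is a multiple of $\varepsilon^{k-2}\phi^l(f)$, where $l\le\min(k,n-1)$ and $f$ is a product of $n-l$ waves. By (1.2), $\|f\|_2\le C\langle t\rangle^{-(n-l-1)/2}$. For $l\le n-2$, also $\|f\|_1\le C\langle t\rangle^{-(n-l-2)/2}$. Using (3.2), (3.3) and $n\ge6$, we get
$$\|q_y\Omega\|\le C\big(\langle t\rangle^{-3/2}+\lambda\big),\qquad\|r_y\Omega\|\le C\big(\varepsilon\langle t\rangle^{-1}+\varepsilon^2\langle t\rangle^{-1/2}+\varepsilon^3\big).\tag{5.2}$$

*Step 2: large times.* At $t=\pm T_1$, replace $u$ by $u_{z_\pm}$ and $\theta(\pm T_1)$ by $\theta(\pm\infty)$. By (1.2) and (3.5), the error is $O(\varepsilon^{-2}T_1^{-1})=O(\varepsilon^{1/2})$. Now apply Theorem 1.4 to $z_\pm+\varepsilon y$. The Weyl relations produce the same phase in $\mathcal H$ and in $\mathcal F$, so $\|(\mathcal J_{\pm T_1}-\mathcal J_{\pm\infty})\psi\|\to0$ for $\psi\in\mathcal C$. Integrating (5.2) from $T$ to $T_1$ gives, for fixed $T\geq1$,
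$$\limsup_{\hbar\to0}\|(\mathcal J_{\pm T}-\mathcal J_{\pm\infty})\psi\|\le C_\psi T^{-1/2}.\tag{5.3}$$

*Step 3: convergence of the vacuum.* For $z=0$ we have $q_y=0$, and the same argument gives $\|W(\vec u_y(0))\Omega-V^+W_0(y)\Omega_0\|\to0$. Hence the vacuum expectations of time-zero Weyl operators with Schwartz data converge to their free values.

Consequently, the norm of a finite sum $\sum_jW(\gamma_j)P_j\Omega$ converges to its free value, whenever
$$P_j=c_j+\phi(f_j)+\phi^2(g_j),\qquad\gamma_j\text{ Schwartz},\quad f_j,g_j\in L^1\cap L^2.$$
Indeed, by (3.2) we may take $f_j,g_j$ compactly supported. Then $P_j$ can be approximated in any $L^p(\nu_0)$, $p<\infty$, by combinations of exponentials $e^{i\phi(f)}$. By Lemma 3.1(a), the approximation also holds in $L^2(\nu_\lambda)$, uniformly in small $\lambda$. In particular, $\|\mathcal J_t\psi\|\to\|\psi\|$ for fixed $t$ and $\psi\in\mathcal C$.

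*Step 4: finite times.* In the free theory, $e^{itH_0}W(\vec u_y(t))\,q_y\,\Omega_0=Q(t)W_0(y)\Omega_0$. Let $\psi(\tau)$, $s\le\tau\le t$, be a continuous, piecewise linear path in $\mathcal C$. By (5.1), (5.2), Step 3 and dominated convergence,
$$\limsup_{\hbar\to0}\|\mathcal J_s\psi(s)-\mathcal J_t\psi(t)\|\le\int_s^t\|\dot\psi(\tau)+iQ(\tau)\psi(\tau)\|\,d\tau .$$

For $\psi\in\mathcal C$, the exact solution $B(\tau,s)\psi$ is continuous in $D(\mathcal N)$ and $C^1$ in $\mathcal F$. Interpolate it linearly on a fine mesh, and then approximate the nodes in $D(\mathcal N)$ by elements of $\mathcal C$. This makes the right-hand side arbitrarily small. Therefore, for $\psi,\psi'\in\mathcal C$,
$$\limsup_{\hbar\to0}\|\mathcal J_s\psi-\mathcal J_t\psi'\|\le\|B(t,s)\psi-\psi'\|.\tag{5.4}$$
By (5.3), this extends to $s=-\infty$ and $t=\infty$.

*Step 5: conclusion.* The maps $\mathcal J_{\pm\infty}$ are isometries and $\mathcal C$ is dense. So (5.4) implies $\|\mathcal J_{-\infty}\psi-\mathcal J_\infty B(z)\psi\|\to0$ for all $\psi\in\mathcal F$, which is (1.3).

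For finite $t$, (5.4) shows that $\Psi_\hbar$ is asymptotically approximated, to any accuracy, by vectors $\mathcal J_t\psi'$ with $\psi'\in\mathcal C$. On these, (1.4) follows from (3.5) and the relation
$$W(\varepsilon f,\varepsilon g)\,W(\vec u/\varepsilon)=e^{i\int(gu-f\dot u)}\,W(\vec u/\varepsilon)\,W(\varepsilon f,\varepsilon g).\qquad∎$$

## A Classical scattering of Schwartz waves

We prove Proposition 1.1. Finite-energy solutions of (1.1) are global and converge in $X$ to free waves as $t\to\pm\infty$. This is due to Nakanishi [22] for $n\ge8$, and to Ikeda, Inui and Okamoto [20, Corollary 1.2] for $n=6$.

On a time interval, let $\|u\|_{\mathcal X}=\|\vec u\|_{L^\infty X}+\|u\|_{L^4L^\infty}$. The Strichartz estimate and Hölder's inequality give
$$\|u\|_{\mathcal X}\le C\|\vec u(t_0)\|_X+C\|Lu\|_{L^1L^2},$$
$$\|u_1\cdots u_{n-1}\|_{L^1L^2}\le C\prod_{i\le4}\|u_i\|_{L^4L^\infty}\prod_{i>4}\|\vec u_i\|_{L^\infty X}.$$
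A free wave has small $L^4L^\infty$ norm near $t=\pm\infty$. By a continuity argument, every finite-energy solution therefore belongs to $\mathcal X(\mathbb R)$.

Let $\Delta_{\rm ret}$ be the retarded propagator of $L$. For large $T$, the map $u\mapsto u_z-\Delta_{\rm ret}u^{n-1}$ is a contraction near $u_z$ in $\mathcal X((-\infty,-T])$. This gives existence and uniqueness.

Let $\Gamma^I$ be a product of the vector fields $\partial_t$, $\partial_x$ and $t\partial_x+x\partial_t$. These commute with the propagators on functions all of whose $\Gamma$-derivatives lie in $L^1L^2$. To see this, insert smooth cutoffs of the form $\vartheta(t/r,x/r)$, whose $\Gamma$-derivatives are bounded uniformly in $r\geq1$, and let $r\to\infty$.

Now $\Gamma^I(u^{n-1})$ equals $(n-1)u^{n-2}\Gamma^Iu$ plus products of $n-1$ factors of lower order. By induction on $|I|$, the $\Gamma^I$-derivatives of the Picard iterates are bounded in $\mathcal X((-\infty,-T])$, with the same $T$ for all $I$. So $\Gamma^Iu$ lies in this space. Divide $[-T,\infty)$ into finitely many intervals on which $\|u\|_{L^4L^\infty}$ is small. The same induction gives $\Gamma^Iu\in\mathcal X(\mathbb R)$. In particular, $u\in C^2(\mathbb R;H^2)$.

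It follows that $\Gamma^I(u^{n-1})\in L^1L^2$, so every $\Gamma^I$-derivative of the outgoing free wave has finite energy. On amplitudes, $\partial_x$ and the boost act as multiples of $p$ and $\omega_1^{1/2}\partial_p\,\omega_1^{1/2}$. Hence $z_+\in\mathcal S$.

Finally, let $d(t)=\sup_{s\ge t}\|\vec u(s)-\vec u_{z_+}(s)\|_X$. Duhamel's formula gives
$$d(t)\le C\int_t^\infty\|u_{z_+}^{n-1}\|_2+C\,d(t)\int_t^\infty\big(\|u\|_\infty+\|u_{z_+}\|_\infty\big)^{n-2}.$$
The first integral is $O(t^{-1})$, since $\|u_{z_+}(s)\|_\infty\le C\langle s\rangle^{-1/2}$. The second tends to zero. Thus $d(t)\le C/t$ for large $t$, and likewise at $-\infty$. The bound on $\|u(t)\|_\infty$ follows from $H^1\subset L^\infty$. ∎
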